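\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Giant chains and giant hyperbolic pieces of\\ random real algebraic links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\centerline{\textbf{Abstract}}
In a smooth real projective threefold, two random surfaces from the linear system of a large
$d$-th power of a real ample line bundle cut out a link in the real locus. We prove that this link is
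entangled on a macroscopic scale. With probability tending to one, in each component of the real locus,
all the knots of diameter larger than $C\log d/\sqrt d$ belong to a single chain, made of at least
$c\sqrt d^3$ knots. In $\R P^3$, or in any rational homology sphere, the complement of the link moreover
has a single hyperbolic piece of volume at least $c\sqrt d^3$. In the scaling limit, the nodal lines of
the complex Bargmann--Fock field of $\R^3$ almost surely contain an unbounded chain.

\section{Introduction}

Does a random real algebraic space curve fall apart into small pieces? The local topology of random
real algebraic varieties is now well understood. D.~Gayet and J.-Y.~Welschinger \cite{GW1,GW2} showed
that every local shape occurs with positive density, while F.~Nazarov and M.~Sodin \cite{NS2} and
I.~Wigman \cite{Wi} obtained asymptotics for the number of components and the Betti numbers. Their
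global topology is a matter of percolation. It was studied by V.~Beffara and D.~Gayet \cite{BG} for
plane curves, and H.~Duminil-Copin, A.~Rivera, P.-F.~Rodriguez and H.~Vanneuville \cite{DRRV} proved
that the scaling limit of a random hypersurface of dimension at least two has an unbounded component.
Both works rest on the sign of the equation, through monotonicity and positive correlations. A space
curve has no sides and these tools are lost. The purpose of this paper is to prove a percolation
theorem for such curves, see Theorems \ref{thm1} and \ref{thm2}.

The framework is that of \cite{GW1,GW2}. Let $X$ be a smooth projective threefold defined over the
reals, with non-empty real locus $\R X$, and let $(L,h)$ be a real holomorphic Hermitian line bundle
of positive curvature over $X$. The curvature defines a K\"ahler metric, hence an $L^2$-scalar product
and a Gaussian measure on the space $\R H^0(X,L^d)$ of real holomorphic sections. Let
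$\sigma=(\sigma_1,\sigma_2)$ be a pair of independent random sections. For large $d$, the set
$$\R C_\sigma=\{x\in\R X\ |\ \sigma_1(x)=\sigma_2(x)=0\}$$
is almost surely a smooth link. For $X=\C P^3$ with the Fubini--Study metric, it is the intersection
of two Kostlan surfaces of degree $d$. Its local topology is described by the following result.

\begin{Theorem}[Gayet--Welschinger \cite{GW2}]\label{thm0}
The expected number of components of $\R C_\sigma$ is $O(\sqrt d^3)$. For every link $\Sigma$ of $\R^3$,
there exists $c_\Sigma>0$ such that for large $d$, the expected maximal number of disjoint balls in each
of which $\R C_\sigma$ contains a copy of $\Sigma$ is at least $c_\Sigma\sqrt d^3$.
\end{Theorem}

This is compatible with $\R C_\sigma$ being a split union of small links. We show that it is not.
Two components of a curve in a three-manifold are said to be \emph{hooked} if one of them bounds an
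embedded disc which meets the other one transversally at a single point. A \emph{chain} is a class of
the equivalence relation generated by this relation.

\begin{Theorem}\label{thm1}
Let $X$ and $(L,h)$ be as above and let $Y$ be a connected component of $\R X$. There exist $c,C>0$
such that, with probability tending to one as $d\to\infty$, the link $\R C_\sigma\cap Y$ has a chain which
\begin{enumerate}
\item consists of at least $c\sqrt d^3$ components,
\item meets every ball of $Y$ of radius $C\log d/\sqrt d$,
\item contains every component of diameter at least $C\log d/\sqrt d$.
\end{enumerate}
\end{Theorem}

The order $\sqrt d^3$ is optimal by Theorem \ref{thm0}. When the first Betti number $b_1(Y)$ vanishes,
hooked components have linking number $\pm1$, so that this chain is a non-split link. In this case much
more is true. Recall that the exterior of a link can be cut along spheres and tori into pieces which are
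Seifert fibered or hyperbolic of finite volume, see \cite[Chapter 1]{AFW}. Our main result is:

\begin{Theorem}\label{thm2}
Under the hypotheses of Theorem \ref{thm1}, assume that $b_1(Y)=0$, for instance that $Y=\R P^3$.
There exists $c>0$ such that, with probability tending to one, one of the pieces of
$Y\setminus\R C_\sigma$ is hyperbolic, has at least $c\sqrt d^3$ cusps and has volume at least $c\sqrt d^3$.
\end{Theorem}

A large \emph{total} volume can be produced by many small local pieces, as M.~Obeidin \cite{Ob} did for
random link diagrams. Theorem \ref{thm2} concerns a single piece. It would not follow from the existence
of a giant component either, since a long knot may be a connected sum of small ones.

At the scale $1/\sqrt d$, the function $\sigma_1+i\sigma_2$ converges to the complex Bargmann--Fock field
$F:\R^3\to\C$, the circular Gaussian field with covariance $e^{-|x-y|^2/2}$.

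\begin{Theorem}\label{thm3}
Almost surely, the curve $F^{-1}(0)$ has an unbounded chain which contains all its unbounded components.
\end{Theorem}

The zero curves of random complex fields are known in physics as vortex lines or cosmic strings.
Simulations and field theory predict that some of them are infinite \cite{VV,NC}, and their linking was
studied numerically in \cite{ODP}. We do not prove the existence of an infinite line, which to our knowledge remains
open, and our arguments do not depend on it. We do not prove the uniqueness of the giant hyperbolic piece either.

The proof establishes that in a box of size $R$, all the long nodal lines of $F$ are chained together.
We first show that they become connected once a few random balls are added, see Proposition \ref{thick}.
We then trade these balls for actual small components of $F^{-1}(0)$, following the enhancement scheme
of M.~Aizenman and G.~Grimmett \cite{AG}, which also underlies \cite{DRRV}. The small components are
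created by a version of the barrier method of \cite{NS1,GW1} which leaves the rest of the curve unchanged
up to isotopy. As $F$ is analytic, this costs a small power of $R$, so the density of balls has to be a
negative power of $R$. This is far below what general arguments such as \cite{DKT} provide, even with
monotonicity. We reach it thanks to the phase of $F$: a weak magnetic field forces almost $R$ lines to
cross the box, and the balls can imitate its effect, see Proposition \ref{flux}.

Section \ref{s2} contains preliminaries on the field $F$. Section \ref{s3} deals with the added balls and
Section \ref{s4} removes them. The three theorems are proved in Section \ref{s5}.

\section{Nodal lines of the Bargmann--Fock field}\label{s2}

We first quantify the stability of a zero curve. We then show that long nodal lines exist with positive
probability, and we end with an estimate on sparse families of cubes. The letters $c$ and $C$ denote
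positive constants which may change from line to line. Until Section \ref{s5} they are absolute.

\subsection{Quantitative transversality}

The points of $\Z^3$ are called \emph{sites} and the cubes $Q_z=z+[-\frac12,\frac12]^3$ \emph{cells}.
We denote by $\Lambda_t$ the union of the cells $Q_z$ with $|z|_\infty\le t$ and by $Z(G)$ the zero set of
a function $G$. An \emph{arc} of $G$ in a cell $Q$ is a component, possibly closed, of $Z(G)\cap Q$.
Given a complex white noise $W$ on $\R^3\times\R^3$, we write
\begin{equation}\label{noise}
F=\sum_{z\in\Z^3}F_z,\qquad
F_z(x)=\pi^{-3/2}\int_{Q_z\times\R^3}e^{-|x-v|^2/2+ik\cdot x-|k|^2/2}\,W(dv,dk).
\end{equation}
The fields $F_z(z+\cdot)$ are independent and identically distributed.

Fix a smooth function $\chi_0:[-\frac12,\frac12]^2\to\C$ which equals one near the boundary and has
exactly two zeros, both transverse. Their indices are then opposite.

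\begin{Definition}
A \emph{pattern} is a smooth function $\chi:Q_z\to\C$ which vanishes transversally, equals $\chi_0$ of the
two tangential coordinates near some faces, called its \emph{ports}, and equals one near the other faces.
\end{Definition}

By the Pontryagin--Thom construction, every oriented tangle which has the required form near the boundary
is the zero set of a pattern. For each pair of faces of $Q_0$, we fix a \emph{standard pattern} whose zero set
consists of two arcs going from one of these faces to the other. Let $\mathcal A$ be the union of all these
arcs. We set
$$\mu_z(G)=\min_f\min_{x\in f}\max\big(|G(x)|,\lambda(d_xG|_{Tf})\big),\qquad
m_z(G)=\min\Big(\mu_z(G),\min_{z+\mathcal A}|G|,\frac1{1+\|G\|_{C^2(Q_z)}}\Big),$$
where $f$ runs over $Q_z$, its faces and its edges, and $\lambda$ is the distance to the non-surjective
linear maps. The functions $\mu_z$ and $m_z$ are $1$-Lipschitz for the $C^1$ and $C^2$-norms respectively.
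Two curves are \emph{equivalent} in a union of cells if they differ there by an isotopy which preserves each cell.

\begin{Lemma}\label{iso}
If $\|G'-G\|_{C^1(Q_z)}<\mu_z(G)$ for every cell of a union of cells, then $Z(G)$ and $Z(G')$ are equivalent there.
\end{Lemma}
\begin{proof}
For $0\le t\le1$, the function $G+t(G'-G)$ vanishes transversally on the cells and on their faces, and does
not vanish on the edges. The resulting isotopy of curves extends to the faces and then to the cells.
\end{proof}

\begin{Lemma}\label{margin}
Let $y$ be a site and $G=\sum_z\alpha_ze^{iA_z\cdot x}F_z$, where $\alpha_z\in\{0,1\}$, $\alpha_y=1$ and
$|A_z|\le1+|z-y|$. For $0<\epsilon<\frac12$, outside an event of probability $C\epsilon^c$, we have
$m_y(G)>\epsilon$ and $G$ has at most $C\log^C(1/\epsilon)$ arcs in $Q_y$.
\end{Lemma}
\begin{proof}
The function $G$ is entire and its supremum on the complex ball of centre $y$ and radius $10$ has bounded
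mean. We may thus assume that this supremum and $\|G\|_{C^2(Q_y)}$ are at most $\epsilon^{-1/10}$.
If $m_y(G)\le\epsilon$, there is a point in an $\epsilon$-net of a $j$-dimensional stratum $f$, or of
$y+\mathcal A$ with $j=1$, where the $1$-jet of $G$ is $C\epsilon^{9/10}$-close to a fixed algebraic cone of
codimension $j+1$. This jet is a uniformly non-degenerate Gaussian vector thanks to the term $F_y$. The
probability is thus at most $C\epsilon^{-j+9(j+1)/10}\le C\epsilon^{1/2}$. If $m_y(G)>\epsilon$, then by
Lemma \ref{iso} the Taylor polynomial of $G$ of degree $C\log(1/\epsilon)$ has as many arcs as $G$, and the
Milnor--Thom bound applies.
\end{proof}

\subsection{Long nodal lines}

From now on, $R$ is a large even integer and
$$\eta=10^{-3},\qquad p=R^{-\eta},\qquad\rho=R^{1-\eta},\qquad r=C_0\sqrt{\log R}.$$
An event is \emph{negligible} if its probability is $O(R^{-100})$. Let $\phi$ be a smooth cut-off function,
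equal to one on $[0,\frac12]$ and to zero on $[1,\infty)$. Inserting $\phi(|x-v|/r)$ in (\ref{noise}) gives a
field $\tilde F$ whose law is invariant under isometries and which at $x$ only depends on the noise over
$B(x,r)$. We have $\E\|F-\tilde F\|_{C^2(Q_0)}\le Ce^{-cr^2}$. By Lemmas \ref{iso} and \ref{margin} we can fix
$C_1$ and then $C_0$ such that, outside a negligible event,
\begin{equation}\label{couple}
\begin{array}{c}
\mu_z(F)>2R^{-C_1}\text{ and $F$ has at most $\log^CR$ arcs in each cell of $\Lambda_{12R}$,}\\
\text{and $Z(F)$ and $Z(\tilde F)$ are equivalent in $\Lambda_{12R}$.}
\end{array}
\end{equation}
The next argument is in the spirit of the use of height functions in \cite{HSW}.

\begin{Lemma}\label{long}
For every $a\ge r$, with probability at least $1/16$, a component of $Z(\tilde F)$ of diameter larger than $a$
meets the square $\Pi=[-5a,5a]^2\times\{0\}$.
\end{Lemma}
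\begin{proof}
For $\epsilon\in\{\pm1\}^{\Z/4}$, multiply the noise by $\epsilon_j$ over the $j$-th quadrant
$\{\pm v_1>0,\pm v_2>0\}$. This gives sixteen fields $F^\epsilon$ with the law of $\tilde F$. It suffices to
show that almost surely one of them has such a component. Assume the contrary.

For each oriented closed curve $\gamma$ disjoint from $\partial\Pi$, fix a $2$-chain $D_\gamma$ bounded by
$\gamma$, which misses the corners of $\Pi$ and lies within distance one of the convex hull of $\gamma$.
Let $s_j$ be the side of $\Pi$ going from the quadrant $j$ to the quadrant $j+1$, and
$$I_j(\epsilon)=\int_{s_j}d\arg F^\epsilon-2\pi\sum_\gamma s_j\cdot D_\gamma,$$
where $\gamma$ runs over the naturally oriented components of $Z(F^\epsilon)$ of diameter at most $a$. The
winding number of $F^\epsilon$ along $\partial\Pi$ is the intersection number of $Z(F^\epsilon)$ with $\Pi$,
so that $\sum_jI_j(\epsilon)=0$ by our assumption.

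Now $I_j$ only depends on the noise within distance $4a$ of $s_j$, and is unchanged when the field changes sign.
It is thus a function $f_j$ of $\epsilon_j\epsilon_{j+1}$. Modulo $2\pi$ it is the difference of the arguments at
the ends of $s_j$, so that $\delta_j=f_j(-1)-f_j(1)$ is an odd multiple of $\pi$. Any two of the four products
$\epsilon_j\epsilon_{j+1}$ can be made negative while the other two are positive. Hence $\delta_i+\delta_j=0$ for
all $i\ne j$, which forces $\delta_j=0$, a contradiction.
\end{proof}

\subsection{Sparse families of cubes}

Subsets of $\Z^n$ are \emph{connected} or \emph{$*$-connected} according to whether steps of Euclidean norm one or
of supremum norm one are used. The \emph{outer boundary} of a finite $*$-connected set is the set of its
$*$-neighbours which are connected to infinity in its complement. It is connected, see \cite{Ti}.

\begin{Lemma}\label{cubes}
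Let $n\in\{2,3\}$ and let $\beta$ be large. Consider a random finite family of cubes $y+[-t,t]^n$ of $\Z^n$, $t\ge1$,
such that any given disjoint cubes of radii $t_i$ all belong to it with probability at most
$\exp(-\beta\sum t_i^{n-1})$. Let $S$ be a finite connected set and $u\ge1$. Outside an event of probability
$\exp(C|S|-\beta u/2)$, one can add to $S$ cubes of radii $t_i'$ with $\sum (t_i')^{n-1}\le Cu$, so as to get a
$*$-connected set whose outer boundary meets no cube of the family. This boundary has at most $C(|S|+u)$ sites.
\end{Lemma}
\begin{proof}
Select disjoint cubes of the family greedily, by decreasing radius. Their triples cover all the cubes of the
family. Take the $*$-component of $S$ in the union of $S$ and of these triples. Its outer boundary meets no
cube of the family. If the selected cubes which it involves satisfy $\sum t_i^{n-1}=k$, their centres lie in a
$*$-connected set containing $S$ with at most $|S|+Ck$ sites. There are thus at most $e^{C(|S|+k)}$ possibilities
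for these cubes, each of probability at most $e^{-\beta k}$. We sum over $k>u$.
\end{proof}

\section{Percolation after adding a few balls}\label{s3}

Let $\cO$ be the union of $Z(\tilde F)$ and of the closed balls of radius $10r$ centred at an independent Poisson
process of intensity $p$. Let $\cO_t$ be the union of $\cO$ and of the balls of radius $40r$ centred at a second
independent Poisson process, of intensity $t$ and increasing with $t$. A \emph{long strand} of a function $G$ is a
component of $Z(G)\cap\Lambda_R$ which meets two cells whose centres are at distance at least $\rho$.
This section is devoted to the following result.

\begin{Proposition}\label{thick}
Outside a negligible event, all the long strands of $\tilde F$ lie in the same component of
$\cO_{3p}\cap\Lambda_{10R}$.
\end{Proposition}

We show in \S\ref{s31} that the component of a long strand has nearly full dimension, and in \S\ref{s32} that
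$\cO$ contains many long paths. These paths then join any two such components.

Let $\omega_z$ consist of the noise over $Q_z$ and of the points of the first process in $Q_z$. These variables
are independent, and $\omega_z$ only affects $\cO$ within distance $10r$ of $Q_z$. We write $\hat S$ for the closed
$1$-neighbourhood of $S\subset\R^3$ and $|\hat S|$ for its volume. We repeatedly use Russo's formula: the derivative
of an expectation $\E\Psi$ with respect to the intensity of a Poisson process is $\int\E D_x\Psi\,dx$, where
$D_x\Psi$ is the effect of adding a ball centred at $x$.

\subsection{The volume of the components}\label{s31}

\begin{Lemma}\label{arm}
The ball $B(0,1)$ is joined in $\cO$ to distance $R^{1-2\eta}$ with probability at least $R^{-2\eta}$.
\end{Lemma}
\begin{proof}
Assume the contrary. For an intensity $p'\le p$, let $\theta(p')\le\frac12$ be the probability that $B(0,1)$ is
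joined to $\partial B(0,R)$. The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, which we use as
in \cite{DRT}, reads $\theta(1-\theta)\le\sum_z\delta_zI_z$. Here $\delta_z$ is the probability that a given
algorithm determining the event reveals $\omega_z$, and $I_z$ is the probability that resampling $\omega_z$ changes
the outcome.

Explore the components which meet $\partial B(0,k)$, for a uniform $k\in[1,R]$. Then $\omega_z$ is revealed only if
$B(z,11r)$ meets this sphere or is joined to it, so that $\delta_z\le Cr^3R^{-2\eta}$. Let $\iota_z$ be the integral over
$x\in Q_z$ of the probability that adding a ball at $x$ changes the outcome. Such a ball covers every change due to
the noise over $Q_z$, so resampling this noise matters with probability at most $2\iota_z$. By Russo's formula
applied to the intensity in $Q_z$ alone, resampling the points of $Q_z$ matters with probability at most $2pe^p\iota_z$.
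Hence $\sum I_z\le C\theta'$ and $(\log\theta)'\ge cR^{2\eta}/r^3$ on $[0,p]$. As $\theta(0)\ge cR^{-2}$ by Lemma
\ref{long}, we get $\theta(p)>1$.
\end{proof}

\begin{Lemma}\label{buffon}
Let $S\subset\R^3$ have volume at most $V$, where $V\ge1$. Let $T$ be a compact set which meets the spheres of centre $0$ and
radii $1,\dots,M$, where $M\ge2$. The mean of $|S-OT|$ over $O\in SO(3)$ is at least $cM|S|/(V^{1/3}\log M)$.
\end{Lemma}
\begin{proof}
Choose $a_j\in T$ with $|a_j|=j$ and set $N(y)=\sum_j1_S(y+Oa_j)$, so that $\int N=M|S|$. The uniform probability
$\nu_\delta$ on the sphere of radius $\delta$ has Fourier transform at most $1/(\delta|k|)$. Splitting Plancherel's
integral at $|k|=|S|^{-1/3}$ gives $\int_S\nu_\delta*1_S\le C|S|^{4/3}/\delta$. Since $|a_i-a_j|\ge|i-j|$, the mean of
$\int N^2$ is at most $CM|S|V^{1/3}\log M$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

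The following device replaces positive correlations. Number the arcs of $\tilde F$ in each cell by some measurable
rule. Let $\cC$ be the component of a given numbered arc in the intersection of $\cO_t$ with a box, or the union of two
such components. Let $D$ be the set of cells within distance $10r+1$ of $\cC$. For each $D_0$, the event $D=D_0$, and
$\cC$ on this event, only depend on the second process and on the $\omega_z$ in $D_0$. Resampling the $\omega_z$ in $D$
therefore produces a set $\cO'$ with the law of $\cO$, independent of the second process and of the original variables in $D$.
It coincides with $\cO$ at distance more than $21r$ from $\cC$. We call $\cO'$ the \emph{fresh copy}.

\begin{Lemma}\label{fat}
Set $V=R^{3-70\eta}$. Outside a negligible event, the component $\cC$ of every long strand in $\cO_p\cap\Lambda_{2R}$
satisfies $|\hat\cC|\ge V$.
\end{Lemma}
\begin{proof}
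Let $M=\lfloor R^{1-12\eta}\rfloor$ and let $T^j_y$ be the union of the components of $\cO\cap B(y,4^jM)$ which meet $B(y,1)$.
If $T_y^0$ reaches distance $M$ from $y$, then $|\hat T_y^{j+1}|\le R^\eta|\hat T^j_y|$ for some $j\le3/\eta$. By Lemma
\ref{arm} and the pigeonhole principle, there are deterministic $j\le3/\eta$ and $v\in[1,R^3]$ such that the rotation invariant event
$$G_y=\{T^0_y\text{ reaches distance }M,\ \ |\hat T^j_y|\ge v,\ \ |\hat T_y^{j+1}|\le2R^\eta v\}$$
has probability at least $R^{-3\eta}$.

Fix a numbered arc of $\Lambda_R$ and let $\cC$ be its component in $\cO_t\cap\Lambda_{2R}$. Let $w$ be the measure with density
$e^{-\mathrm{dist}(x,\Lambda_R)/M}$ and $m=w(\hat\cC)$. Set $\Psi=\log\frac{R^4}{m+v}$ if the arc lies on a long strand and
$|\hat\cC|<V$, and $\Psi=0$ otherwise. Adding a ball cannot increase $\Psi$. Assume that $\Psi>0$. Let $U$ be the set of
points $y$ such that, in the fresh copy, $G_y$ holds and $T^j_y$ meets $\hat\cC$.

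The set $\cC\cap\Lambda_R$ contains $c\rho/M\ge cR^{11\eta}$ points at mutual distances larger than $4^{j+1}M$, and each of them
contributes at least $cR^{-3\eta}v$ to the mean of $w(U)$. Moreover, Lemma \ref{buffon}, applied to the intersections of $\hat\cC$
with the superlevel sets of the density of $w$, bounds this mean from below by $cR^{-3\eta}Mm/(V^{1/3}\log M)$. Altogether,
the mean of $w(U)$ given $\cC$ is at least $cR^{8\eta}(m+v)$. Remove from $U$ the points within distance $40r$ of $\cC$, whose
measure is at most $Cr^3m$, and the points $y$ with $B(y,4^jM)\not\subset\Lambda_{2R}$, whose measure is at most one. Declare $U$
empty on the negligible event that $\cO'$ has more than $R^\eta$ components in some cell of $\Lambda_{3R}$. The mean of $w(U)$ remains at least
$R^{7\eta}(m+v)$.

For $y\in U$, follow a path of $T^j_y$ from $B(y,1)$ until it first comes at distance $30r$ from $\cC$. This path lies in $\cO$.
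Partition $U$ into sets $U_z$ according to the cell $Q_z$ where the path ends. A ball of radius $40r$ centred in $Q_z$ increases $m$
by at least $w(U_z)$. If the paths of $y$ and $y'$ end on the same component of $\cO'\cap Q_z$, then $y'\in\hat T^{j+1}_y$. Hence
$w(U_z)\le2R^{2\eta}v$, and the ball decreases $\Psi$ by at least
$$\frac12\min\Big(1,\frac{w(U_z)}{m+v}\Big)\ge\frac{w(U_z)}{4R^{2\eta}(m+v)}.$$
Russo's formula gives $\frac d{dt}\E\Psi\le-\frac14R^{5\eta}\PP(\Psi>0)\le-R^{4\eta}\E\Psi$. At $t=p$, the probability that $\Psi>0$ is thus
at most $4e^{-R^{3\eta}}\log R$. By (\ref{couple}), only $R^4$ numbered arcs need to be considered.
\end{proof}

\subsection{A weak magnetic field}\label{s32}

A \emph{flow} in a set is a finite family of paths of this set with non-negative weights, such that the paths meeting any given
cell have total weight at most one. Its \emph{value} is the sum of the weights. We denote by $\Phi(S)\le CR^3$ the largest value of a
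flow in $S\cap\Lambda_{9R}$ from $\Lambda_R$ to $\partial\Lambda_{9R}$. It increases with $S$ and is invariant under isotopies which preserve each cell.

\begin{Proposition}\label{flux}
For large $R$, we have $\E\Phi(\cO)\ge R^{1-3\eta}$.
\end{Proposition}
\begin{proof}
Let $\kappa=R^{-1-2\eta}$, $A_z=(0,\kappa z_1,0)$ and $F^A=\sum_ze^{iA_z\cdot x}F_z$. For $a\in\Z^3$, the field $F^A(a+\cdot)$ has the law of
$e^{iA_a\cdot x}F^A$, so that the law of $Z(F^A)$ is $\Z^3$-periodic. Lemma \ref{margin} applies to $F^A$ in $\Lambda_{12R}$.

\emph{Step 1. Many lines of $F^A$ cross the box.} Since $\E(\bar F_z\nabla F_z)$ is real, Gaussian regression gives
$$\E\,\nabla\arg F^A(x)=\sum_z\E|F_z(x)|^2A_z=(0,\kappa x_1+O(\kappa),0).$$
The signed number of zeros in a horizontal section of $\Lambda_K$ is the winding number of $F^A$ along its boundary. Integrating over the
height, we get as $K\to\infty$
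$$\E\int_{Z(F^A)\cap\Lambda_K}dx_3=\frac\kappa{2\pi}|\Lambda_K|+O(K^2).$$
Cut each component of $Z(F^A)\cap\Lambda_K$ into successive \emph{pieces}, each ending when it first reaches distance $20R$ from its origin,
and a remainder. A closed component without any piece contributes zero to the integral. The integral is thus at most $40R$ times the number of
pieces and of components meeting $\partial\Lambda_K$, and the latter have mean number $O(K^2)$. Let $K\to\infty$ and use periodicity. The largest number
$N$ of non-overlapping pieces starting in $\Lambda_R$ then satisfies $\E N\ge c\kappa R^2$. These pieces reach $\partial\Lambda_{9R}$, and each arc
meets at most two of them. By Lemma \ref{margin}, $\E N^2\le CR^6$ and $\Phi(Z(F^A))\ge N/\log^CR$ outside a negligible event. Hence
$\E\Phi(Z(F^A))\ge2R^{1-3\eta}$.

\emph{Step 2. Reduction to finitely many variables.} The field $e^{iA_z\cdot x}F_z$ has the law of the integral (\ref{noise}) with $|k|^2$ replaced by
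$|k-A_z|^2$. Restrict this integral to $|k|\le\log R$ and let $P_z$ be its Taylor polynomial of degree $\lfloor\log^3R\rfloor$ at $z$. Denote
by $\lambda_z^0$ the law of $P_z$, and by $\lambda^1_z$ the corresponding law when $A_z$ is replaced by $0$. Only the sites of $\Lambda_{10R}$ matter. Set
$G=\sum_z\phi(|x-z|/r)P_z$. The restriction of $k$ and, by Cauchy's estimates on balls of radius $\log R$, the Taylor approximation
cause errors of mean $O(e^{-c\log^2R})$, while the cut-off costs $O(e^{-cr^2})$. Provided $C_0$ was chosen large enough, outside a negligible event $Z(G)$
is thus equivalent in $\Lambda_{9R}$ to $Z(F^A)$ under the laws $\lambda^0_z$, and to $Z(\tilde F)$ under the laws $\lambda^1_z$.

The laws $\lambda^0_z$ and $\lambda^1_z$ are centred Gaussian in dimension at most $\log^{10}R$. The ratio of their covariance forms is
$1+O(R^{-2\eta}\log R)$, as is the ratio of $e^{-|k-A_z|^2}$ to $e^{-|k|^2}$. Set $\lambda^t_z=(1-t)\lambda^0_z+t\lambda^1_z$. It follows that
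$\lambda^1_z-\lambda^0_z=g_z\lambda_z^t$, where $|g_z|\le p/2$ outside a set which is negligible for both laws.

\emph{Step 3. Interpolation.} Let the $P_z$ be independent with laws $\lambda_z^t$, and add to $Z(G)$ balls of radius $2r$ with intensity $tp$.
Write $\Phi$ for the value on this set and $\Phi^z$ for the value after resampling $P_z$. As $g_z$ has mean zero,
$$\frac d{dt}\E\Phi=p\int\E D_x\Phi\,dx+\sum_z\E\big(g_z(P_z)(\Phi-\Phi^z)\big).$$
A ball centred at $x\in Q_z$ covers all the changes due to $P_z$, so that $\E|\Phi-\Phi^z|=2\E(\Phi^z-\Phi)_+\le2\E D_x\Phi$. The derivative is therefore at
least $-R^{-90}$. Finally, at $t=1$, the isotopy from $Z(G)$ to $Z(\tilde F)$ sends each ball into the concentric ball of radius $10r$.
\end{proof}

\begin{Corollary}\label{join}
Let $S,T\subset\Lambda_{2R}$ be compact sets with $|\hat S|,|\hat T|\ge V$. The largest value of a flow from $\hat S$ to $\hat T$ in $\cO\cap\Lambda_{10R}$ has mean
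at least $R^{4/5}$.
\end{Corollary}
\begin{proof}
Integration in polar coordinates gives $\delta\le7R$ such that $\int_{\hat S}\nu_\delta*1_{\hat T}\ge cV^2/R^3$. Take an optimal flow for $\Phi(\cO)$ and stop each path
when it first reaches distance $\delta$ from its origin. Apply an independent uniform rotation, followed by a translation uniform in $B(0,10R)$. This preserves the law of $\cO$,
and each path now goes from $\hat S$ to $\hat T$ with probability at least $cV^2/R^6$. Keep these paths, which lie in $\Lambda_{10R}$, and divide their weights by $27$.
We get a flow of mean value at least $cR^{1-143\eta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{thick}]
Fix two numbered arcs of $\Lambda_R$. For $p\le t\le2p$, let $\cC_1$ and $\cC_2$ be their components in $\cO_t\cap\Lambda_{10R}$. Call \emph{contact} a cell within distance $30r$ of
both, and let $K$ be the number of contacts. Set $\Psi=(\lceil\sqrt R\rceil-K)_+$ if $\cC_1\ne\cC_2$ and both arcs satisfied the conclusion of Lemma \ref{fat} at time $p$. Set $\Psi=0$ otherwise.

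Assume that $\Psi>0$ and apply Corollary \ref{join} to the fresh copy associated with $\cC_1\cup\cC_2$. The paths which meet a contact have total weight at most $K\le\sqrt R$. Any other path has a
portion which stays at distance at least $30r$ from $\cC_1\cup\cC_2$, starts at distance $30r$ from $\cC_1$ and ends at distance $30r$ from $\cC_2$. This portion lies in $\cO$. A ball of radius $40r$
centred in its initial cell attaches it to $\cC_1$. Then the components merge or the final cell becomes a new contact, so that $\Psi$ decreases by at least one. By the definition of a flow, the mean number of such
initial cells is at least $R^{4/5}-\sqrt R$. Hence $\frac d{dt}\E\Psi\le-R^{1/5}\E\Psi$.

It follows that at time $2p$, outside a negligible event, the components of any two long strands coincide or have at least $\sqrt R$ contacts. In the latter case they merge before time $3p$, except with
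probability $e^{-p\sqrt R}$.
\end{proof}

\section{From balls to clasps}\label{s4}

We now replace the balls of Proposition \ref{thick} by components of $Z(F)$. We find in \S\ref{s41} short routes along which $F$ is stable, and in \S\ref{s42} we create new components along these routes.
Let $G$ be a function with $\mu_z(G)>0$ in the cells under consideration. A \emph{ring} is a closed component of $Z(G)$ which meets at most $\log^2R$ cells.

\begin{Definition}\label{clasp}
A closed component of $Z(G)$ contained in a cell $Q$ is a \emph{clasp} if it is the only one in $Q$ with the following property. It bounds a disc in the interior of $Q$, whose interior meets $Z(G)$
transversally at exactly two points, and these points lie on two distinct components, at least one of which is a ring.
\end{Definition}

The intersection number of such a disc with an arc of $Q$ only depends on its boundary. The two arcs which it meets are thus determined by the clasp, and we say that the clasp \emph{joins} them.
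The \emph{network} of $G$ is the union of $Z(G)\cap\Lambda_{10R}$ and of the rings contained in $\Lambda_{11R}$, where two of its arcs are declared connected when a clasp joins them.

\begin{Definition}
The function $G$ is \emph{good} if $\mu_z(G)>0$ in $\Lambda_{12R}$, if a component of $Z(G)\cap\Lambda_{R/10}$ meets two cells at distance at least $10\rho$, and if all the long strands of $G$ are connected in its network.
\end{Definition}

This property only depends on the equivalence class of $Z(G)$ in $\Lambda_{12R}$.

\begin{Proposition}\label{good}
The probability that $F$ is good tends to one as $R\to\infty$.
\end{Proposition}

We interpolate through a \emph{mixed network}. Let $q\le4p$ and $0<s<1$. Independently of each other and of $F$, each site $z$ is \emph{solid} with probability $q$ and each cell is \emph{active} with probability $s$.
For each solid $z$, we add to the network of $F$ the intersection of the \emph{solid cube} $z+\Lambda_{41r}$ with $\Lambda_{10R}$. We only use the clasps which lie in active cells. The components of this network are called \emph{clusters}.

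\subsection{Stable routes}\label{s41}

Set $F^{y,t}=\sum_{|z-y|_\infty\le t}F_z$ and $\xi_y=\sup_ze^{|z-y|^2/4}\|F_y\|_{C^2(Q_z)}$, which has finite mean. For an integer $t\ge1$, the cube $y+\Lambda_t$ is an \emph{obstacle} if
$$m_y(F^{y,t})\le2e^{-t^2/100}\qquad\text{or}\qquad\xi_y\ge e^{t^2/100}.$$
This event only depends on the noise over the cube, and has probability at most $Ce^{-ct^2}$ by Lemma \ref{margin}. A site is \emph{$\tau$-regular} if it lies in no obstacle of radius at least $\tau$.
If $\tau$ is a large integer and $z$ is $\tau$-regular, then
\begin{equation}\label{regular}
m_y(F)\ge e^{-\tau^2/100}\,e^{-|y-z|^2/100}\quad\text{for every site $y$.}
\end{equation}
Indeed, let $t=\max(\tau,|y-z|_\infty)$, so that $m_y(F^{y,t})>2e^{-t^2/100}$. If $u=|v-y|_\infty>t$, the cube $v+\Lambda_{2u}$ contains $z$, so that $\xi_v\le e^{u^2/25}$. Hence
$\|F-F^{y,t}\|_{C^2(Q_y)}\le C\sum_{u>t}u^2e^{u^2/25-u^2/4}\le e^{-t^2/100}$.

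\begin{Lemma}\label{route}
There is an absolute constant $\tau$ such that for every large integer $\ell$, there is $s_0\in(0,\frac12)$ with the following property. Let $R$ be large, $s\le s_0$ and $x$ be a site. Outside a negligible event, for any two clusters
which contain long strands and meet $x+\Lambda_{42r}$, there is a self-avoiding path of sites $\cP\subset B(x,\log^2R)$ such that:
\begin{enumerate}
\item $2\le|\cP|\le C\ell^{-1/4}\log R$, and its two end cells contain an arc of the first and of the second cluster respectively;
\item its cells are inactive and disjoint from the solid cubes;
\item its sites are $\ell$-regular, and those at distance more than $C\ell$ from its ends are $\tau$-regular.
\end{enumerate}
\end{Lemma}
\begin{proof}
Call an obstacle of radius $t$ \emph{light} if $\tau\le t\le\ell^{3/4}$ and \emph{heavy} if $t>\ell^{3/4}$. For $b\in\Z^3$, the \emph{block} $\ell b+\Lambda_\ell$ is \emph{permeable} if it has a \emph{core}, that is a set
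containing $95\%$ of its sites, any two of which are joined in $\ell b+\Lambda_{2\ell}$ by a path of length at most $C\ell$ avoiding the light obstacles.

We claim that a block fails to be permeable with probability at most $e^{-c\ell^{5/4}}$. Fix a small $\epsilon>0$. Consider a row of the block in the direction $e_j$, and the plane through it parallel to $(e_j,e_{j+1})$, the indices being taken modulo $3$.
Obstacles whose traces on this plane are disjoint are themselves disjoint. So Lemma \ref{cubes} applies to the traces of the light obstacles near the block, with $\beta\to\infty$ as $\tau\to\infty$. Take $u=\epsilon\ell$, take for $S$ an adjacent parallel row,
and fix $\tau$ so that the exceptional event has probability at most $e^{-\ell}$. Outside this event, the outer boundary given by the lemma has at most $C\ell$ sites. It contains all but $C\epsilon\ell$ sites of our row, namely those whose perpendicular line misses the added cubes.

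Planes at distance more than $5\ell^{3/4}$ are independent. So the probability that $\epsilon\ell$ parallel planes each contain an exceptional row is at most $2^{2\ell+1}(C\ell e^{-\ell})^{c\epsilon\ell^{1/4}}$. If this happens in none of the three directions, a proportion
$1-C\epsilon$ of the pairs of sites of the block are joined by following three rows in succession. Some site is then joined in this way to $95\%$ of the others, which proves the claim.

For $j\ge6$, call $b+[-j,j]^3$ a \emph{barrier} if the block $b$ contains the centre of a heavy obstacle or of a solid cube of radius $t$ with $\lceil t/\ell\rceil=j-5$. For $j=6$, call it a barrier also if the block is not permeable or contains an active cell.
This event only depends on the variables in $\ell b+\Lambda_{j\ell}$. Its probability is at most $\exp(-c\ell^{5/4}j^2)$ if $\ell$ is large, then $s_0$ small and $R$ large. For solid cubes, this is because $j^2\le C\ell^{-2}\log R$ and $q\le4R^{-\eta}$.
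If $b$ lies in no barrier, its block is permeable and $\ell b+\Lambda_{3\ell}$ meets no heavy obstacle, solid cube or active cell.

Apply Lemma \ref{cubes} to the barriers meeting $B(x/\ell,\log^2R)$. Take for $S$ the surface of a cube of radius $\lceil50r/\ell\rceil$ around $x/\ell$, so that $|S|\le C\ell^{-2}\log R$, and take $u=C\ell^{-5/4}\log R$. Outside a negligible event, we get a connected set of at most
$C\ell^{-5/4}\log R$ blocks, outside all barriers, which surrounds $x+\Lambda_{42r}$. Both clusters cross these blocks, where they consist of arcs. Choose two distinct cells there containing such arcs. Adjacent blocks share half of their sites, so that their cores meet. Join each of the two cells
to a core by a shortest path, join the cores to one another, and erase the loops.
\end{proof}

\subsection{Creation of a ring and two clasps}\label{s42}

The Cameron--Martin space of $F$, with norm $\|\cdot\|_H$, contains the functions $P(x)e^{-|x|^2/2}$ for all complex polynomials $P$, together with their translates. If $g$ is smooth with compact support and $\epsilon>0$, one of these functions $u$ satisfies
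\begin{equation}\label{approx}
\|u-g\|_{C^1(Q_y)}\le\epsilon\,e^{-|y|^2/10}\quad\text{for every site $y$.}
\end{equation}
Indeed, the expansion of $ge^{|x|^2/4}$ in Hermite functions $P(x)e^{-|x|^2/4}$ converges in the Schwartz space.

\begin{Lemma}\label{surgery}
For every large $\ell$, every large $R$ and every site $x$, there is a deterministic finite set $\mathcal H$ of functions, with
$$\log|\mathcal H|+\max_{u\in\mathcal H}\|u\|_H^2\le C\ell^{-1/4}\log R,$$
such that the following holds. Let $\cP$ be as in Lemma \ref{route} and let $\alpha,\alpha'$ be arcs of $F$ in its two end cells. Then for some $u\in\mathcal H$, the curve $Z(F+u)$ is equivalent in $\R^3$ to the disjoint union of $Z(F)$ and of closed curves contained in the
cells of $\cP$. One of these curves is a ring, and the end cells contain clasps which join it to $\alpha$ and to $\alpha'$.
\end{Lemma}
\begin{proof}
Define a smooth function $\chi$ as follows. It equals one outside the cells of $\cP$. In an inner cell of $\cP$, it is the standard pattern whose ports are the faces crossed by $\cP$. In the end cell containing $\alpha$, it is a pattern with a single port, whose zero set is disjoint from $Z(F)$ and consists of
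\begin{itemize}
\item an arc joining the two zeros of the port;
\item the boundary of a thin disc which meets this arc once, meets $\alpha$ once and meets nothing else;
\item three small meridians around each closed component of $Z(F)$ contained in the cell.
\end{itemize}
The other end is treated alike. Then $Z(F\chi)=Z(F)\sqcup Z(\chi)$ and the arcs close up into a ring. In an end cell, a disc bounded by an old component has non-zero intersection number with at least three arcs, and a disc bounded by a meridian with exactly one.
So the boundary of the thin disc is a clasp, and $Z(F\chi)$ has the required form.

For $m>0$, the functions $G$ on $Q_0$ with $m_0(G)\ge m$ form a relatively compact subset of $C^1(Q_0)$. On its closure, $\mu_0\ge m$ and $|G|\ge m$ on $\mathcal A$. An end pattern which suits $G$ also suits its neighbours, and $\mu_0(G\chi)$ is positive and continuous in $G$.
By (\ref{regular}), the end patterns can thus be taken from a finite list which only depends on $\ell$. Moreover, $\mu_z(F\chi)\ge\mu_\ell>0$ on all the cells of $\cP$, and $\mu_z(F\chi)\ge\mu_*>0$ at distance more than $C\ell$ from its ends, where $\mu_*$ is absolute.

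It remains to approximate $F(\chi-1)$. By a partition of unity, it is a sum of functions $g_z$, $z\in\cP$, supported in $z+\Lambda_1$. Their $C^2$-norms are bounded by an absolute constant at distance more than $C\ell$ from the ends, and by a constant depending on $\ell$ otherwise.
By compactness and (\ref{approx}), given $\epsilon_z>0$ there is $u_z$ such that
$$\|u_z-g_z\|_{C^1(Q_y)}\le\epsilon_ze^{-|y-z|^2/10}\quad\text{for every $y$,}$$
where $u_z(z+\cdot)$ belongs to a finite list which only depends on $\epsilon_z$ and on the $C^2$-bound. Choose an absolute $\epsilon_*$, small compared with $\mu_*$ and $e^{-\tau^2/100}$. Choose $\epsilon_\ell\le\epsilon_*$, small compared with $\mu_\ell$ and $e^{-\ell^2/100}$.
Take $\epsilon_z=\epsilon_\ell$ within distance $\ell'$ of the ends and $\epsilon_z=\epsilon_*$ elsewhere. Here $\ell'$ only depends on $\ell$, and is so large that the latter sites cause a total error less than $\mu_\ell/2$ within distance $C\ell$ of the ends.

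Set $u=\sum u_z$. Then $\|F+u-F\chi\|_{C^1(Q_y)}<\mu_y(F\chi)$ for every $y$. This holds by construction for $y\in\cP$, and by (\ref{regular}) for $y\notin\cP$. So Lemma \ref{iso} applies. The scalar products $\langle u_z,u_{z'}\rangle_H$ have Gaussian decay in $z-z'$, so that
$\|u\|^2_H\le C|\cP|+C(\ell)$. Finally, the number of possible $u$ with $|\cP|\le n$ is at most $C(\ell)e^{Cn}\log^6R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
The box $\Lambda_{R/10}$ has room for $cR^{3\eta}$ independent applications of Lemma \ref{long} with $a=30\rho$. Together with (\ref{couple}), this gives the first two conditions of goodness.

Let $\Theta$ be the proportion of pairs of long strands which lie in distinct clusters, or zero if there is no pair. By Proposition \ref{thick} and (\ref{couple}), $\E\Theta=O(R^{-100})$ for $q=4p$, since every cell containing a Poisson point can be made solid.
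Let $I_x$ be the expected decrease of $\Theta$ when $x$ is made solid, and $J_z$ the expected decrease when $Q_z$ is made active. We claim that for a suitable $\ell$, all $q\le4p$ and $s_0/2\le s\le s_0$,
\begin{equation}\label{AGineq}
I_x\le R^{\eta/2}\sum_{|z-x|\le\log^2R}J_z+R^{-50}.
\end{equation}

Denote by $\Delta_{z,z'}(G)$ the decrease of $\Theta$ for the field $G$ when both $Q_z$ and $Q_{z'}$ are made active. Suppose that making $x$ solid connects two long strands. Outside a negligible event, Lemmas \ref{route} and \ref{surgery} apply to their clusters and give
$u\in\mathcal H$ and end cells $Q_z,Q_{z'}$. The new components of $Z(F+u)$ lie in inactive cells away from the solid cubes, and the clasps of the active cells are unchanged. So the two strands are still disconnected for $F+u$, and they become connected when $Q_z$ and $Q_{z'}$
are made active. Averaging over the pairs of strands,
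$$I_x\le\sum_{u\in\mathcal H}\ \sum_{z,z'\in B(x,\log^2R)}\E\Delta_{z,z'}(F+u)+O(R^{-100}).$$
By the Cameron--Martin formula, the logarithm of the density of $F+u$ with respect to $F$ is Gaussian, with mean and variance $O(\|u\|_H^2)$. If $\ell$ is large, it exceeds $\frac\eta4\log R$ with negligible probability under the law of $F+u$. Hence
$$\E\Delta_{z,z'}(F+u)\le R^{\eta/4}\,\E\Delta_{z,z'}(F)+O(R^{-100})\le R^{\eta/4}(J_z+J_{z'}/s)+O(R^{-100}).$$
As $|\mathcal H|\le R^{\eta/8}$ for large $\ell$, this proves (\ref{AGineq}).

Now move $(q,s)$ along the segment from $(4p,s_0/2)$ to $(0,s_0)$. By Russo's formula, the derivative of $\E\Theta$ is
$$\frac{4p}{1-q}\sum_xI_x-\frac{s_0}{2(1-s)}\sum_zJ_z,$$
where only $O(R^3)$ sites contribute. It is at most $CR^{-47}$ by (\ref{AGineq}), because $pR^{\eta/2}\log^6R\to0$. Thus $\E\Theta\le CR^{-47}$ at $(0,s_0)$, and a fortiori for the network of $F$. By (\ref{couple}) there are at most $R^4$ long strands, so that $\Theta$ is zero or at least $R^{-8}$.
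The result follows from Markov's inequality.
\end{proof}

\section{The giant piece of a random real algebraic link}\label{s5}

We first give a deterministic criterion for a link to have a large hyperbolic piece. We then transfer Proposition \ref{good} to the sections of $L^d$ and deduce the three theorems by renormalization.

\subsection{A criterion for hyperbolicity}

A set of vertices of a graph is \emph{inseparable} if it remains in one component whenever two edges are cut.

\begin{Lemma}\label{graph}
Let $\Gamma$ be a finite connected graph with $N\ge7$ marked vertices of valence two, the other ones having valence four. Assume that whenever two edges are cut, all but at most two marks remain in one component.
Then $\Gamma$ has an inseparable set of at least $N/4$ vertices of valence four.
\end{Lemma}
\begin{proof}
Every non-empty proper set of vertices is left by a positive even number of edges. Call it \emph{small} if this number is two and it contains at most two marks. If two small sets meet or are joined by an edge, their union is left by two edges, by submodularity of this number in the first case.
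Its complement has at least three marks, so the union is small. The maximal small sets are thus disjoint and non-adjacent. They cover the marks, so there are at least $N/2$ of them. The edges leaving them end on at least $N/4$ vertices of valence four which lie in no small set.
These are inseparable, since one side of any cut by two edges is small.
\end{proof}

\begin{Proposition}\label{hyp}
Let $\mathcal L$ be a link in a closed connected three-manifold $Y$ with $b_1(Y)=0$. Let some of its components bound disjoint discs, and assume that the interior of each disc meets $\mathcal L$ transversally at two points, on distinct components.
Let $\Gamma$ be the graph obtained from the remaining components by identifying the two punctures of each disc. Assume that distinct components $c_1,\dots,c_k$, $k\ge4$, each pass through a vertex of an inseparable set $\mathcal V$.
Then $Y\setminus\mathcal L$ has a hyperbolic piece with at least $k$ cusps.
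\end{Proposition}
\begin{proof}
As $b_1(Y)=0$, the manifold $Y$ is orientable, its spheres and tori separate, and the meridians of $\mathcal L$ are independent in $H_1(Y\setminus\mathcal L;\mathbb Q)$. All surfaces are taken transverse to the discs. We perform surgeries on them along subdiscs bounded by innermost circles of intersection.
For points away from the subdisc, a surgery preserves the parity of the number of surfaces which separate them.

Let $S$ be a sphere which misses $\mathcal L$, or meets it transversally at two points of a component $K$ which is not the boundary of one of the discs. We claim that all the $c_i\ne K$ lie on the same side of $S$. A circle of $S$ is homologous to zero or to a meridian of $K$, the latter exactly when it separates the two points.
A circle of intersection with a disc therefore encloses in this disc either no puncture, or a single one, on $K$. So the surgeries replace $S$ by spheres which miss the discs and meet $\mathcal L$ in at most two points each, on $K$, and they do not touch the $c_i\ne K$.
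Each of these spheres has all the discs of $\mathcal V$ on one side, hence all the $c_i\ne K$. The claim follows.

Now let $T$ be a torus in $Y\setminus\mathcal L$. We claim that all but at most one of the $c_i$ lie on the same side of $T$. Perform surgeries along unpunctured subdiscs as long as possible. The spheres which appear do not separate the $c_i$ and may be discarded.
Assume that a torus remains. If an innermost circle encloses a single puncture, it is essential on the torus, and one more surgery gives a sphere as in the first claim. Otherwise every circle encloses both punctures of its disc. Then these punctures lie on the same side of the torus, and so do all the $c_i$.

By the first claim, the $c_i$ all belong to one irreducible summand of the exterior of $\mathcal L$. Its decomposition along tori is dual to a tree. Orient each edge towards the side containing at least $k-1$ of the $c_i$, and let $P$ be a piece with no outgoing edge. Each boundary torus of $P$ cuts off at most one $c_i$, so exactly
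$k$ of them cut off one. If $P$ were Seifert fibered, a vertical annulus between two of these would produce a torus cutting off exactly two of the $c_i$. This contradicts the second claim. So $P$ is hyperbolic by Thurston's theorem, see \cite[Chapter 1]{AFW}.
\end{proof}

\subsection{Renormalization}

Let $x_0\in\R X$. Choose a chart $\psi$ of $\R X$ centred at $x_0$, whose differential at $x_0$ is a suitable fixed multiple of an isometry, and a real unit frame $e$ of $L$ over this chart. Set
$$F_d(x)=\lambda_d\,\frac{\sigma_1+i\sigma_2}{e^d}\big(\psi^{-1}(x/\sqrt d)\big),$$
where $\lambda_d$ makes the variance one at the origin. The covariance of $F_d$ is a rescaled Bergman kernel, and we use two known facts about it, see \cite{BSZ}, \cite[Theorem 0.1]{MM} and, for the real setting, \cite[\S3]{Le}.
\begin{enumerate}
\item[(a)] Uniformly in $x_0$ and in $|a|\le\epsilon\sqrt d$, the covariance of $F_d(a+\cdot)$ converges to $e^{-|x-y|^2/2}$ in $C^\infty_{loc}$ as $d\to\infty$ and $\epsilon\to0$.
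\item[(b)] Its derivatives of order $k$ are bounded by $C_ke^{-c|x-y|}$.
\end{enumerate}
Let $\mathcal B=[-n,n]^3\cap\Z^3$, where $n=\lfloor\epsilon\sqrt d/R\rfloor$. A site $b\in\mathcal B$ is \emph{good} if $F_d(Rb/2+\cdot)$ is good, and \emph{bad} otherwise. Two adjacent good sites have long strands which share a curve.

\begin{Lemma}\label{peierls}
For every $\delta>0$ there exist $R$ and $\epsilon$ such that for large $d$, every $S\subset\mathcal B$ consists of bad sites with probability at most $\delta^{|S|}$.
\end{Lemma}
\begin{proof}
Passing to a fixed proportion of $S$, we may assume that its sites are at mutual distances at least $100$. View $f_b=F_d(Rb/2+\cdot)$ as a Gaussian vector of the Sobolev space $H^4(\Lambda_{12R})\subset C^2$. By (b), the trace norms of the cross-covariances satisfy
$\sum_{b'\ne b}\|\Gamma_{bb'}\|_1\le\gamma=e^{-cR}$. Let $\Gamma'$ be the off-diagonal part of the covariance of $(f_b)_{b\in S}$, and let $N$ be block diagonal with blocks $\sum_{b'\ne b}(\Gamma_{bb'}\Gamma_{bb'}^*)^{1/2}$. Then $N\pm\Gamma'\ge0$ by polar decomposition.
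Let $(g_b)$ be an independent Gaussian vector with covariance $N-\Gamma'$. The vectors $f_b+g_b$ are then independent. Moreover, $N-\Gamma'$ has norm at most $2\gamma$ and diagonal blocks of trace at most $\gamma$, so that
\begin{equation}\label{expmoment}
\E\exp\Big(\sum_{b\in S'}\frac{\|g_b\|^2}{8\gamma}\Big)\le e^{|S'|}\quad\text{for every }S'\subset S.
\end{equation}

Let $\mathcal U_j$ be the open set of good functions with $\mu_z>jR^{-C_1}$ in $\Lambda_{12R}$. By Proposition \ref{good}, (\ref{couple}) and (a), the probability that $f_b\in\mathcal U_2$ is arbitrarily close to one if $R$ is large, then $\epsilon$ small and $d$ large. The same then holds for $f_b+g_b\in\mathcal U_1$.
By Lemma \ref{iso}, if $b$ is bad then $f_b+g_b\notin\mathcal U_1$ or $\|g_b\|\ge cR^{-C_1}$. One of these two events occurs for half of the sites of $S$. We conclude by independence in the first case and by (\ref{expmoment}) in the second.
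\end{proof}

Call \emph{wall} a $*$-connected subset of $\mathcal B$ at least half of whose sites are bad. A site is \emph{safe} if it is at distance more than $10|\Sigma|$ from every wall $\Sigma$. Safe sites are good.

\begin{Lemma}\label{safe}
If $\delta$ is small, the following holds with probability tending to one as $d\to\infty$.
\begin{enumerate}
\item The proportion of safe sites is at least $1-C\delta^{1/3}$.
\item The safe sites lie in one component $\mathcal K$ of the set of good sites, and $\mathcal K$ meets every connected subset of $\mathcal B$ of diameter at least $C\log n$.
\item If at most $k_0$ sites are deleted, the safe sites at distance more than $10k_0$ from them remain connected through good sites.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Lemma \ref{peierls}, there are $j$ disjoint walls of size $k$ with probability at most $\binom{|\mathcal B|}j(C\sqrt\delta)^{kj}$. For $j_k=\lfloor|\mathcal B|\delta^{k/3}\rfloor+1$, this is at most $(C\delta^{1/6})^{kj_k}$, and the sum of these terms over $k$ tends to zero.
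So with probability tending to one, for every $k$ there are at most $|\mathcal B|\delta^{k/3}$ disjoint walls of size $k$. Then all walls have size at most $C\log n$. Every wall of size $k$ meets a member of a maximal disjoint family of such walls, so at most $C|\mathcal B|\sum_kk^3\delta^{k/3}$ sites are unsafe.

Let $b$ be a safe site which is not deleted, and let $\mathcal K$ be its component in the set of good undeleted sites. Let $U$ be a component of $\mathcal B\setminus\mathcal K$. The set $\Sigma$ of sites of $U$ adjacent to $\mathcal K$ consists of bad or deleted sites, and it is $*$-connected, see \cite[Lemma 2.1]{DP} or \cite{Ti}.
Either $\Sigma$ is a wall, or it has fewer than $2k_0$ sites and contains a deleted one. We may assume that $k_0<n$, so the complement in $\mathcal B$ of the smallest box containing $\Sigma$ is connected. Hence $U$ or $\mathcal K$ lies in this box.
If no site is deleted, it has to be $U$ because $b$ is safe. Then $U$ has diameter at most $C\log n$ and contains no safe site, which proves (2). In general, this box contains no safe site at distance more than $10k_0$ from the deleted ones, which proves (3).
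\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Fix a small $\delta$, then $R$ and $\epsilon$, and assume the conclusions of Lemma \ref{safe}. A clasp is hooked to the two components which it joins. So the long strands of all the sites of $\mathcal K$ lie in a single chain. A curve of diameter $C\log d$ in the rescaled chart crosses the cubes
$Rb/2+[-R/4,R/4]^3$ of a connected set of sites, one of which belongs to $\mathcal K$. It therefore contains a long strand of this site. Likewise, every ball of radius $C\log d$ contains a long strand of a site of $\mathcal K$.

Cover $Y$ by finitely many such charts, centred at a $c\epsilon$-dense set of points. They are nearly isometric to one another. If two of the centres are at distance at most $3c\epsilon$, then by Lemma \ref{safe}(1) some safe site of one chart lies within rescaled distance $R/2$ of a safe site of the other.
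The curve of diameter $10\rho$ of the first site is then part of a long strand of both. As $Y$ is connected, all the charts give the same chain. This proves the last two assertions of Theorem \ref{thm1}.

We now work in one chart, and choose a disc for each clasp used by the network of a good site. These discs lie in the interiors of distinct cells, so they are disjoint. Let $\Gamma$ be the component of the graph of Proposition \ref{hyp} which contains the long strands of $\mathcal K$.
Select $N\ge c\sqrt d^3$ safe sites whose mutual distances exceed a large constant, and mark a point of a long strand of each, other than a vertex. Suppose that $\Gamma$ is cut at two points. Delete the sites $b$ for which $Rb/2+\Lambda_{12R}$ contains one of them. Their number is bounded, and the networks of the other sites are unaffected.
By Lemma \ref{safe}(3), all but at most two marks remain connected. Lemma \ref{graph} thus provides an inseparable set of $N/4$ vertices.

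Each of these vertices lies on a ring, and a ring passes through at most $\log^2R$ vertices. This gives at least $N/(4\log^2R)$ distinct components of our chain, which completes the proof of Theorem \ref{thm1}. If $b_1(Y)=0$, Proposition \ref{hyp} gives a hyperbolic piece with at least as many cusps.
Finally, a hyperbolic three-manifold with $k$ cusps has volume at least $k$ times that of the regular ideal tetrahedron \cite{Ad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The proof of Lemma \ref{peierls} applies to $F$, with $\mathcal B=\Z^3$. For small $\delta$, Peierls' argument shows that almost surely the good sites have an infinite component $\mathcal K$ whose complement only has finite components. The long strands of $\mathcal K$ lie in one chain, which is unbounded.
Every unbounded component of $Z(F)$ crosses a site of $\mathcal K$, and hence belongs to this chain.
\end{proof}

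\begin{thebibliography}{99}
\bibitem{Ad} C. Adams, \emph{Volumes of $N$-cusped hyperbolic $3$-manifolds}, J. London Math. Soc. 38 (1988).
\bibitem{AG} M. Aizenman, G. Grimmett, \emph{Strict monotonicity for critical points in percolation and ferromagnetic models}, J. Stat. Phys. 63 (1991).
\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{$3$-manifold groups}, European Mathematical Society, 2015.
\bibitem{BG} V. Beffara, D. Gayet, \emph{Percolation of random nodal lines}, Publ. Math. IH\'ES 126 (2017).
\bibitem{BSZ} P. Bleher, B. Shiffman, S. Zelditch, \emph{Universality and scaling of correlations between zeros on complex manifolds}, Invent. Math. 142 (2000).
\bibitem{DP} J.-D. Deuschel, A. Pisztora, \emph{Surface order large deviations for high-density percolation}, Probab. Theory Related Fields 104 (1996).
\bibitem{DKT} H. Duminil-Copin, G. Kozma, V. Tassion, \emph{Upper bounds on the percolation correlation length}, arXiv:1902.03207.
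\bibitem{DRT} H. Duminil-Copin, A. Raoufi, V. Tassion, \emph{Exponential decay of connection probabilities for subcritical Voronoi percolation in $\R^d$}, Probab. Theory Related Fields 173 (2019).
\bibitem{DRRV} H. Duminil-Copin, A. Rivera, P.-F. Rodriguez, H. Vanneuville, \emph{Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\ge3$}, Ann. Probab. 51 (2023).
\bibitem{GW1} D. Gayet, J.-Y. Welschinger, \emph{Lower estimates for the expected Betti numbers of random real hypersurfaces}, J. London Math. Soc. 90 (2014).
\bibitem{GW2} D. Gayet, J.-Y. Welschinger, \emph{Expected topology of random real algebraic submanifolds}, J. Inst. Math. Jussieu 14 (2015).
\bibitem{HSW} A. Holroyd, O. Schramm, D. Wilson, \emph{Finitary coloring}, Ann. Probab. 45 (2017).
\bibitem{Le} T. Letendre, \emph{Variance of the volume of random real algebraic submanifolds}, Trans. Amer. Math. Soc. 371 (2019).
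\bibitem{MM} X. Ma, G. Marinescu, \emph{Exponential estimate for the asymptotics of Bergman kernels}, Math. Ann. 362 (2015), arXiv:1310.3776.
\bibitem{NC} A. Nahum, J. T. Chalker, \emph{Universal statistics of vortex lines}, Phys. Rev. E 85 (2012).
\bibitem{NS1} F. Nazarov, M. Sodin, \emph{On the number of nodal domains of random spherical harmonics}, Amer. J. Math. 131 (2009).
\bibitem{NS2} F. Nazarov, M. Sodin, \emph{Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions}, J. Math. Phys. Anal. Geom. 12 (2016).
\bibitem{Ob} M. Obeidin, \emph{Volumes of random alternating link diagrams}, arXiv:1611.04944.
\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm, R. Servedio, \emph{Every decision tree has an influential variable}, Proc. 46th FOCS (2005).
\bibitem{ODP} K. O'Holleran, M. R. Dennis, M. J. Padgett, \emph{Topology of light's darkness}, Phys. Rev. Lett. 102 (2009).
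\bibitem{Ti} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013).
\bibitem{VV} T. Vachaspati, A. Vilenkin, \emph{Formation and evolution of cosmic strings}, Phys. Rev. D 30 (1984).
\bibitem{Wi} I. Wigman, \emph{On the expected Betti numbers of the nodal set of random fields}, Anal. PDE 14 (2021).
\end{thebibliography}

\end{document}
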